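\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper, margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}

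\title[Effective linear independence of values of $L$ functions]{Effective linear independence of values of Dirichlet $L$ functions and of their products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\chi$ be a Dirichlet character. Consider the vector formed by $1$ and the values $L(\chi,i)$, where $2\leq i\leq s$ and $i$ and $\chi$ have opposite parities. We give an explicit lower bound for its distance to any algebraic subspace of dimension at most $c(s/\log s)^{2/3}$. When the products of two values are added to the coordinates, the admissible dimension rises to $cs/\log s$. In both cases the exponent of the height tends to the optimal value $1$ as $c\to0$. Mistiaen's theorem says that the first distance is non-zero up to dimension $c\sqrt{s/\log s}$. Our inequalities neither use nor follow from the recently announced algebraic independence of these values. The proof combines dilates and products of one meromorphic function, a zero estimate for difference equations, and a height inequality.
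\end{abstract}

\maketitle

\section{Introduction}

Ball and Rivoal \cite{BR} proved in 2001 that the $\Q$-span of $1,\zeta(3),\zeta(5),\dots,\zeta(s)$ has dimension at least a constant times $\log(s)$. Nishimoto \cite{Nis} and Fischler \cite{Fi18,Fi20} carried this over to Dirichlet $L$-functions. The logarithmic order was first exceeded by Fischler \cite{Fi26}, by means of Siegel's lemma.

\begin{theorem}[Fischler, 2026]
If the odd integer $s$ is large enough, at least $0.21\sqrt{s/\log(s)}$ of the numbers $1,\zeta(3),\zeta(5),\dots,\zeta(s)$ are linearly independent over $\Q$.
\end{theorem}

Mistiaen \cite{Mi} extended this to all characters. Given a Dirichlet character $\chi$, write
\[
I_s=\big\{i\in\Z \;\big|\; 2\leq i\leq s,\ \chi(-1)=(-1)^{i-1}\big\}.
\]

\begin{theorem}[Mistiaen]\label{thm:Mi}
Let $\chi$ have conductor $N$, and let $\K=\Q(e^{2i\pi/\varphi(N)})$. There is an explicit $\mathcal{C}_N\in[0.21,\,0.42\sqrt2]$ such that, if $s$ is large enough,
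\[
\dim_\K\Span_\K\big\{L(\chi,i)\;\big|\;i\in I_s\big\}\geq\frac{\mathcal{C}_N}{[\K:\Q]\sqrt N}\sqrt{\frac{s}{\log(s)}}.
\]
\end{theorem}

A parallel line of work counts irrational values \cite{FSZ,LY}. For $\zeta$, Fischler, Lai, Sprang and Zudilin \cite{FLSZ} reached $2.78\sqrt{s\log\log(s)/\log(s)}$, using the Hankel determinants of Fauzan's work on $\zeta(5)$. Kumar and Tosi \cite{KT} treat real characters.

In December 2026, OpenAI announced, with a Lean development, that all the values above are algebraically independent. We know this statement through \cite[Input 4.4]{Xi} (see also \cite{Li}); we have not checked it and we do not use it. It determines the dimension in Theorem \ref{thm:Mi} exactly. As stated there, however, it is qualitative: it excludes exact relations and says nothing about approximate ones.

The present paper deals with approximate relations. Let $\K\subset\C$ be a number field. We put $\K_\infty=\R$ if $\K\subset\R$ and $\K_\infty=\C$ otherwise, and
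\[
\delta=[\K:\Q]/[\K_\infty:\R].
\]
For a place $v$ of $\K$, let $n_v=[\K_v:\Q_v]/[\K_\infty:\R]$. Let $\|\cdot\|_v$ be the Euclidean norm if $v$ is infinite and the maximum norm if $v$ is finite, the absolute values extending the usual ones on $\Q$. Following Schmidt \cite{Sch}, up to normalization, the height of a subspace $F\subseteq\K^\ell$ with basis $\bm f_1,\dots,\bm f_d$ is
\[
H(F)=\prod_v\|\bm f_1\wedge\dots\wedge\bm f_d\|_v^{n_v}\geq1,
\]
with $H(\{0\})=1$. For $\K=\Q$ it is the covolume of $F\cap\Z^\ell$. For $\bm\xi\in\C^\ell$, let $\dist(\bm\xi,F)$ be the Euclidean distance from $\bm\xi$ to the complex span $F_\C$ of $F$.

The coordinates of $\bm\xi$ span a $\K$-space of dimension greater than $d$ exactly when $\dist(\bm\xi,F)\neq0$ for all $F$ of dimension $d$. So an effective form of Theorem \ref{thm:Mi} is a lower bound for this distance in terms of $H(F)$. Nesterenko's criterion \cite{Ne} is proved through such bounds, and with the linear forms of \cite{BR} it reaches $d$ of order $\log(s)$. Li \cite{Li} recently treated the case $d=1$ for Hurwitz zeta values of fixed weight and large denominator. Our main result is the following.

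\begin{theorem}\label{thm:A}
Let $\chi$ be a Dirichlet character modulo $N\geq1$, and let $\K\subset\C$ be any number field containing its values. Let $s\geq2$, and let $\bm\xi_1\in\C^{\ell_1}$ have coordinates $1$ and $L(\chi,i)$, $i\in I_s$. Let $d\geq1$ be an integer such that
\[
\eta_1:=11\sqrt{\delta d\big(N+\sqrt{Nd}\big)\frac{\log(s)}{s}}<1 .
\]
Then every subspace $F\subseteq\K^{\ell_1}$ of dimension $d$ satisfies
\[
\dist(\bm\xi_1,F)\geq e^{-s^7}H(F)^{-1/(1-\eta_1)}.
\]
\end{theorem}

With products of two values, the range of $d$ becomes linear in $s$, up to a logarithm.

\begin{theorem}\label{thm:B}
Let $\chi,N,\K,s$ be as above. Let $\bm\xi_2\in\C^{\ell_2}$ have coordinates $1$, $L(\chi,i)$ and $L(\chi,i)L(\chi,j)$, where $i,j\in I_s$ and $i\leq j$. Let $d\geq1$ be an integer such that
\[
\eta_2:=11\sqrt{3\delta dN\frac{\log(s)}{s}}<1 .
\]
Then every subspace $F\subseteq\K^{\ell_2}$ of dimension $d$ satisfies
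\[
\dist(\bm\xi_2,F)\geq e^{-s^7}H(F)^{-1/(1-\eta_2)}.
\]
\end{theorem}

In terms of linear forms, this gives an independence measure at every height.

\begin{corollary}\label{cor:forms}
Let $(\bm\xi,\ell,\eta)$ be $(\bm\xi_1,\ell_1,\eta_1)$ or $(\bm\xi_2,\ell_2,\eta_2)$, with $\eta<1$, and let $B\geq1$. Consider the vectors $\bm a\in\cO_\K^\ell$ all of whose conjugates have Euclidean norm at most $B$. Those that satisfy
\begin{equation}\label{eq:small}
|\bm a\cdot\bm\xi|<\ell^{-1}e^{-s^7}B^{1-\delta\ell/(1-\eta)}
\end{equation}
span a subspace of codimension at least $d+1$. In particular, there is a set of $d+1$ coordinates, depending on $B$, on which no non-zero solution is supported.
\end{corollary}

Forgetting the heights, we get the next corollary. It improves on Theorem \ref{thm:Mi}, but unlike the three statements above it also follows from the announced algebraic independence.

\begin{corollary}\label{cor:dim}
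For every $s\geq2$, the coordinates of $\bm\xi_2$ span a $\K$-space of dimension at least $s/(363\,\delta N\log(s))$. If $s$ is large enough,
\[
\dim_\K\Span_\K\big\{L(\chi,i)\;\big|\;i\in I_s\big\}\geq\frac{0.04}{\delta^{2/3}N^{1/3}}\left(\frac{s}{\log(s)}\right)^{2/3}.
\]
\end{corollary}

\begin{remark}
The exponents are asymptotically optimal as $\eta\to0$. Take for instance $\chi$ real and $\K=\Q$. Dirichlet's theorem gives, for arbitrarily large $q$, a line of height $O(q)$ at distance $O(q^{-1-1/(\ell-1)})$ from $\bm\xi$. Adjoining coordinate vectors increases neither the height nor the distance. Hence $1/(1-\eta)$ cannot be replaced by $1$, whatever the constant in front. Likewise, the box principle always gives a non-zero $\bm a$ with $|\bm a\cdot\bm\xi|=O(B^{1-\delta\ell})$.
\end{remark}

\begin{remark}
The theorems depend on $\K$ only through $\delta$, so the field may vary with $F$. They contain no unspecified threshold on $s$, so $N$ and $\delta$ may grow with $s$.
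\end{remark}

\begin{remark}
One expects the generic behaviour: the exponent $\ell/(\ell-d)+\varepsilon$ should be admissible for every $d<\ell$. We fall short of this, both in the range of $d$ and in the size of $\eta$. In particular, we obtain no irrationality measure for an individual value.
\end{remark}

\section{Structure of the proof}\label{sec:2}

The two theorems are proved together.

\begin{notation}\label{not}
Let $m=1$ for Theorem \ref{thm:A} and $m=2$ for Theorem \ref{thm:B}. We drop the index $m$ from $\bm\xi_m,\ell_m,\eta_m$. Thus
\begin{equation}\label{eq:eta}
\eta^2=121\,\delta d\kappa\,\frac{\log(s)}{s}<1,\qquad
\kappa=\begin{cases}N+\sqrt{Nd}&\text{if }m=1,\\ 3N&\text{if }m=2.\end{cases}
\end{equation}
We index the coordinates of $\C^\ell$ by the monomials of degree at most $m$ in indeterminates $X=(X_i)_{i\in I_s}$, the index $0$ standing for the monomial $1$. Each $\bm x\in\C^\ell$ then defines a linear form $P\mapsto\langle\bm x,P\rangle$ on polynomials of degree at most $m$ in $X$. We have $\langle\bm x,1\rangle=x_0$, and $\langle\bm\xi,P\rangle$ is the value of $P$ at $X_i=L(\chi,i)$.

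Let $K\geq s^6$ be an integer, to be chosen in Section \ref{sec:6}. We set $h=\lceil s/2\rceil$ and
\begin{gather*}
A=\begin{cases}\big\lceil\sqrt{d/(8N)}\,\big\rceil&\text{if }m=1,\\1&\text{if }m=2,\end{cases}\qquad R=4ANK,\qquad w=2R+1,\\
n=\begin{cases}w+\lceil dK/A\rceil&\text{if }m=1,\\2w+K&\text{if }m=2.\end{cases}
\end{gather*}
Finally, $\phi^{[q]}$ stands for $\phi^{(q)}/q!$, and $[z^i]\phi$ for the coefficient of $z^i$ in $\phi$.
\end{notation}

Since $\kappa\geq\max(2,N)$, \eqref{eq:eta} forces $s>1000$ and $d,N\leq s/800$. For $m=1$ we have $A^2N\leq d/4+2N$ and $8AN+d/A\leq8N+2\sqrt{8Nd}$. It follows that, in both cases,
\begin{equation}\label{eq:par}
A^2N\leq s/3,\qquad h\geq2d,\qquad 8K<w,\qquad mw\leq n\leq8\kappa K.
\end{equation}

In Section \ref{sec:3}, we start from a meromorphic function $g$ whose Taylor coefficients are the numbers $2L(\chi,i)$. We multiply it by a binomial polynomial, differentiate, and dilate the variable by $a\leq A$. For $m=2$ we also multiply the resulting functions in pairs. Their first $h$ Taylor coefficients at $K$ integers form a matrix $\Theta(\bm\xi)$ whose entries are linear in $\bm\xi$.

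In Section \ref{sec:4}, we show that the coefficients of $\Theta$ have size $e^{O(n\log s)}$ and that the singular values of $\Theta(\bm\xi)$ decay geometrically.

In Section \ref{sec:5}, we prove that $\Theta$ is non-degenerate on every subspace of dimension $d$ not contained in $\{x_0=0\}$. This requires $d$ times as many columns as rows, and that requirement governs the range of $d$. Dilations meet it with $n/K$ of order $N+\sqrt{Nd}$. Products meet it with $n/K$ of order $N$.

In Section \ref{sec:6}, a height inequality turns these properties into a bound for $\dist(\bm\xi,F)$.

\smallskip
Several ingredients are borrowed. Dilations underlie the elimination technique of \cite{FSZ,LY}. The binomial polynomial plays the role of the differentiation process of \cite{Fi26,Mi}, and it leads to the same denominators; a similar polynomial occurs in \cite[\S4.1]{Li}. Smallness comes from a whole matrix, as with Laurent's interpolation determinants \cite{La} and the Hankel determinants of \cite{FLSZ}. The zero estimate is a difference analogue of Shidlovskii's lemma \cite[Chapter 3]{Sh}; difference equations also give non-vanishing in \cite[\S5]{FLSZ} and \cite[\S4.2]{Li}. The height argument is a form of Bost's slope inequality \cite{Bo}.

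\section{Construction of the matrices}\label{sec:3}

Subsection \ref{ss:g} introduces $g$ and its difference equation. Subsection \ref{ss:ring} models it in a polynomial ring, and Subsection \ref{ss:mat} defines $\Theta$.

\subsection{A generating function}\label{ss:g}

For $\nu\in\Z$ let $c_\nu=\sgn(\nu)\chi(\nu)$, so that $c_0=0$. The function
\[
g(z)=\sum_{\nu\neq0}c_\nu\left(\frac1{\nu-z}-\frac1\nu\right)
\]
is meromorphic on $\C$, with at most simple poles, at the non-zero integers. We also set
\[
f(z)=2\sum_{i\in I_s}X_iz^{i-1}\in\Z[X][z].
\]

\begin{lemma}\label{lem:g}
We have $g(z)\equiv\langle\bm\xi,f(z)\rangle \bmod z^s$. If $b\geq0$ is a multiple of $N$, then
\begin{equation}\label{eq:rb}
r_b(z):=g(z+b)-g(z)=\sum_{\nu=-b}^{0}\frac{c_{\nu+b}-c_\nu}{\nu-z}.
\end{equation}
\end{lemma}

\begin{proof}
We have $g(0)=0$, and for $i\geq2$
\[
[z^{i-1}]g=\sum_{\nu\neq0}c_\nu\nu^{-i}=\big(1-\chi(-1)(-1)^i\big)L(\chi,i).
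\]
This gives the congruence. Next, $g(z+b)-g(z)$ is the limit of $\sum_{|\nu|\leq V}c_\nu\big(\frac1{\nu-b-z}-\frac1{\nu-z}\big)$ as $V\to\infty$. Shift the index by $b$ in the first part. The boundary terms tend to $0$, and $c_{\nu+b}=c_\nu$ when $\nu>0$ or $\nu<-b$.
\end{proof}

We remove the poles closest to the origin by setting
\[
W(z)=\binom{z+R}{w}=\frac1{w!}\prod_{u=-R}^{R}(z-u),\qquad \Phi(z)=W(z)g(z).
\]
Then $\Phi$ is holomorphic for $|z|<R+1$. For a multiple $b$ of $N$ with $0\leq b\leq R$, let
\[
P_b(z)=W(z+b)r_b(z),\qquad Q_b(z)=\frac{W(z+b)}{W(z)},\qquad \Phi_b(z)=W(z+b)f(z)+P_b(z).
\]
By \eqref{eq:rb}, $P_b$ is a polynomial of degree less than $w$. The rational function $Q_b$ has degree $0$ and denominator $\prod_{u=0}^{b-1}(z-R+u)$. Lemma \ref{lem:g} gives
\begin{equation}\label{eq:cong}
\langle\bm\xi,\Phi_b(z)\rangle\equiv\Phi(z+b)\bmod z^s.
\end{equation}

\subsection{A difference ring}\label{ss:ring}

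Let $\cA$ be the polynomial ring over $\C(t)$ in indeterminates $Y_{a,q}$, where $1\leq a\leq A$ and $0\leq q<h$. For $G\in\cA$, let $\widetilde G(t)$ be the meromorphic function obtained by substituting $g^{[q]}(aNt)$ for $Y_{a,q}$. Define a $\C$-algebra endomorphism $\sigma$ of $\cA$ by
\[
\sigma(t)=t+1,\qquad\sigma(Y_{a,q})=Y_{a,q}+r_{aN}^{[q]}(aNt).
\]
Then $\widetilde{\sigma G}(t)=\widetilde G(t+1)$. Since $r_{b+b'}(z)=r_b(z)+r_{b'}(z+b)$, we have
\begin{equation}\label{eq:sigk}
\sigma^k(Y_{a,q})=Y_{a,q}+r_{aNk}^{[q]}(aNt),\qquad k\geq0.
\end{equation}
Let $\ev_0:\cA\to\C(t)[X]$ be the morphism of $\C(t)$-algebras sending $Y_{a,q}$ to $f^{[q]}(aNt)$, and let $\ev_k=\ev_0\circ\sigma^k$. We put
\[
Z_{a,q}=\sum_{l=0}^qW^{[q-l]}(aNt)\,Y_{a,l},\qquad\text{so that}\qquad\widetilde Z_{a,q}(t)=\Phi^{[q]}(aNt).
\]
This change of variables is triangular and invertible, so the monomials $Z^\alpha$ form a $\C(t)$-basis of $\cA$. Let $\cM$ be the free $\C[t]$-module spanned by those with $|\alpha|\leq m$. Its rank is $Ah+1$ if $m=1$ and $\binom{h+2}2$ if $m=2$, hence at most $s^2$.

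\begin{lemma}\label{lem:Z}
Let $0\leq k<K$. With $b=aNk$, we have
\begin{align}
\sigma^k(Z_{a,q})&=\sum_{l=0}^qQ_b^{[q-l]}(aNt)\,Z_{a,l}+P_b^{[q]}(aNt),\label{eq:sigZ}\\
\ev_k(Z_{a,q})&=\Phi_b^{[q]}(aNt).\label{eq:evZ}
\end{align}
For $G\in\cM$, the element $\ev_k(G)$ lies in $\C[t,X]$, has degree at most $m$ in $X$, and satisfies
\begin{equation}\label{eq:jets}
\langle\bm\xi,\ev_k(G)\rangle\equiv\widetilde G(t+k)\bmod t^h.
\end{equation}
\end{lemma}

\begin{proof}
Write $Y_a=\sum_qY_{a,q}y^q$, $Z_a=\sum_qZ_{a,q}y^q$ and $z=aNt+y$, and compute in $\cA[y]/(y^h)$. We have $Z_a=W(z)Y_a$, and \eqref{eq:sigk} gives
\[
\sigma^k(Z_a)=W(z+b)\big(Y_a+r_b(z)\big)=Q_b(z)Z_a+P_b(z).
\]
This is \eqref{eq:sigZ}. Applying $\ev_0$ replaces $Y_a$ by $f(z)$, which gives \eqref{eq:evZ}. By \eqref{eq:cong}, the congruence \eqref{eq:jets} holds for $G=Z_{a,q}$ modulo $t^{s-q}$, and $s-q\geq s-h+1\geq h$. The general case follows, since $\ev_k$ and the substitution $X_i=L(\chi,i)$ are ring morphisms.
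\end{proof}

\subsection{Definition of the matrices}\label{ss:mat}

The \emph{weight} of a non-zero element of $\cA$ is
\[
\wt\Big(\sum_\alpha B_\alpha(t)Z^\alpha\Big)=\max_\alpha\big(\deg B_\alpha+w|\alpha|\big).
\]
The elements of $\cM$ of weight at most $n$, together with $0$, form a $\C$-vector space with basis
\[
\cB=\Big\{\tbinom tjZ^\alpha\;\Big|\;|\alpha|\leq m,\ 0\leq j\leq n-w|\alpha|\Big\}.
\]
The elements of $\cB$ with $|\alpha|=m$ number $Ah(n-w+1)$ if $m=1$ and $\frac12h(h+1)(K+1)$ if $m=2$. By the choice of $n$ and by \eqref{eq:par},
\begin{equation}\label{eq:count}
\#\cB>dKh.
\end{equation}

Let $D_u=\operatorname{lcm}(1,\dots,u)$, with $D_0=1$, and set
\[
\Delta_u=\prod_{j=1}^sD_{\lfloor u/j\rfloor},\qquad \Delta=\Delta_n(D_w\Delta_w)^m.
\]
For $\bm x\in\C^\ell$, we define $\Theta(\bm x)=\sum_{j=0}^{\ell-1}x_j\Theta_j$ as the matrix with entries
\[
\Theta(\bm x)_{(k,i),G}=\Delta\cdot\big\langle\bm x,[t^i]\ev_k(G)\big\rangle,\qquad0\leq k<K,\quad0\leq i<h,\quad G\in\cB.
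\]
It has at most $Khs^2(n+1)\leq n^4$ entries.

\section{Upper bounds on the coefficients and the singular values}\label{sec:4}

This section checks assumptions $(i)$ and $(ii)$ of the criterion of Section \ref{sec:6}, with
\[
U=3n\log(s).
\]
We shall use that, for $|z|\leq w/2$ and any integer $|u|\leq R$,
\begin{equation}\label{eq:W}
|W(z)|\leq\frac{w^w}{w!}\leq e^w,\qquad\left|\frac{W(z)}{z-u}\right|\leq\frac{e^w}{w}.
\end{equation}

\subsection{Upper bound on the coefficients}

The denominators below are those of \cite[Lemma 2]{Fi26} and \cite[\S3.2]{Mi}.

\begin{lemma}\label{lem:den}
Let $P\in\Q[z]$ have degree at most $u$, with $P(\Z)\subseteq\Z$. Then $\Delta_u[z^i]P\in\Z$ for $0\leq i\leq s$. If moreover $P$ vanishes at an integer $\nu$, the polynomial $D_uP(z)/(z-\nu)$ maps $\Z$ to $\Z$.
\end{lemma}

\begin{proof}
The polynomial $P$ is a $\Z$-combination of $1$ and of the $\binom zl=\pm\frac zl\prod_{0<j<l}(1-\frac zj)$, $1\leq l\leq u$. So $[z^i]P$ is a $\Z$-combination of inverses of products of $i$ distinct integers in $[1,u]$. The $p$-adic valuation of such a product is at most
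\[
\sum_{e\geq1}\min\big(s,\lfloor u/p^e\rfloor\big)=\sum_{j=1}^s\#\{e\geq1\mid p^e\leq u/j\}=v_p(\Delta_u).
\]
If $P(\nu)=0$, then $P$ is a $\Z$-combination of the $\binom{z-\nu}l=\frac{z-\nu}l\binom{z-\nu-1}{l-1}$, $1\leq l\leq u$. This gives the second claim.
\end{proof}

Rosser and Schoenfeld \cite[Theorem 12]{RS} proved that $\log(D_u)\leq1.04u$ for all $u$. Hence $\log(\Delta_u)\leq1.04u(1+\log(s))$. As $mw\leq n$ and $s>1000$, we get
\begin{equation}\label{eq:Delta}
\log(\Delta)+3n\leq1.04n\big(2\log(s)+3\big)+3n\leq U.
\end{equation}

\begin{proposition}\label{prop:coef}
The matrices $\Theta_0,\dots,\Theta_{\ell-1}$ have entries in $\cO_\K$. In every embedding of $\K$ into $\C$, the sum of the squared moduli of all their entries is at most $e^{2U}$.
\end{proposition}

\begin{proof}
Let $0\leq k<K$, $b=aNk$ and $0\leq i,q<h$. By \eqref{eq:evZ} and \eqref{eq:rb},
\[
[t^i]\ev_k(Z_{a,q})=\binom{q+i}i(aN)^i\,[z^{q+i}]\Big(W(z+b)f(z)+\sum_{\nu=-b}^0(c_{\nu+b}-c_\nu)\frac{W(z+b)}{\nu-z}\Big).
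\]
Since $q+i\leq s$, Lemma \ref{lem:den} shows that $D_w\Delta_w$ times this polynomial lies in $\cO_\K[X]$. It also shows that $\Delta_n[t^i]\binom{t+k}j\in\Z$ for $j\leq n$. The first claim follows.

Fix an embedding of $\K$. For $P\in\K[t,X]$, let $|P|$ be the sum of the moduli of the coefficients of $P$ truncated modulo $t^h$; this quantity is submultiplicative. By \eqref{eq:W} and Cauchy's inequality, the coefficients of $W(z+b)$ are at most $e^w$ in modulus, and those of $W(z+b)/(\nu-z)$ are at most $e^w/w$. As $|c_{\nu+b}-c_\nu|\leq2$, $b<w$ and $w>8s^6$, we obtain
\[
|\ev_k(Z_{a,q})|\leq h(2AN)^s(2s+2)e^w\leq e^{2w}.
\]
Moreover $\big|\binom{t+k}j\big|\leq\binom{K+j-1}j\leq2^{K+j}$. So $|\ev_k(G)|\leq2^Ke^{2n}$ for $G\in\cB$. The sum to be bounded is therefore at most $n^4(\Delta2^Ke^{2n})^2\leq(\Delta e^{3n})^2$, and \eqref{eq:Delta} applies.
\end{proof}

\subsection{Upper bound on the singular values}

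\begin{proposition}\label{prop:sing}
For every integer $j\geq0$, there is a matrix of rank at most $j$ whose distance to $\Theta(\bm\xi)$, in operator norm, is at most $e^{U-j}$.
\end{proposition}

\begin{proof}
Since $w$ is odd, on the circle $|z|=w/2$ we have
\[
|g(z)|\leq\sum_{\nu\geq1}\frac{w}{\nu\,|\nu-w/2|}\leq\sum_{1\leq\nu\leq w}2w+\sum_{\nu>w}\frac{2w}{\nu^2}\leq2w^2+2\leq e^w.
\]
By \eqref{eq:W} and the maximum principle, $|\Phi|\leq e^{2w}$ on the disc $|z|\leq w/2$. If $|t|\leq3K$, then $|aNt|+1\leq R$, so that $|\widetilde Z_{a,q}(t)|\leq e^{2w}$ by Cauchy's inequality. Also $\big|\binom tu\big|\leq2^{3K+u}$. Hence, for $G\in\cB$, the function $\widetilde G$ is holomorphic near the disc $|t|\leq3K$, and bounded by $8^Ke^{2n}$ on it.

By \eqref{eq:jets}, the column $G$ of $\Theta(\bm\xi)$ lists Taylor coefficients of $\Delta\widetilde G$ at $0,\dots,K-1$. Replace each $\widetilde G$ by the first $j$ terms of its Taylor series at $0$. The new matrix has rank at most $j$, because these polynomials lie in a space of dimension $j$.

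On the disc $|t|\leq K$, the discarded tail is at most $\frac32\,3^{-j}8^Ke^{2n}$. Its Taylor coefficients at $0,\dots,K-1$ obey the same bound. So the two matrices differ in norm by at most
\[
\tfrac32\,n^2\Delta\,3^{-j}8^Ke^{2n}\leq\Delta e^{3n-j}\leq e^{U-j},
\]
where we used $n>8K$ and \eqref{eq:Delta}.
\end{proof}

\section{A zero estimate}\label{sec:5}

We now check assumption $(iii)$ of the criterion. The estimate has to be uniform in $F$, since $K$ will be chosen in terms of $H(F)$.

\begin{proposition}\label{prop:zero}
Let $F\subseteq\K^\ell$ have dimension $d$. Let $F_0=\{\bm x\in F\mid x_0=0\}$, and suppose that there is some $\bm e\in F\setminus F_0$. Then the restriction of $\Theta(\bm e)$ to $\bigcap_{\bm x\in F_0}\ker\Theta(\bm x)$ has rank at least $(K-s^5)h$.
\end{proposition}

Subsection \ref{ss:stable} proves the functional independence we need. In Subsection \ref{ss:zero}, we translate an element of least weight in the common kernel of all $\Theta(\bm x)$, $\bm x\in F$, and compare degrees.

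\subsection{Stable subspaces}\label{ss:stable}

The reduction to degree one in the next proof is classical in difference algebra; compare \cite{Ka}.

\begin{lemma}\label{lem:one}
Let $\cS$ be a non-zero $\C(t)$-subspace of $\cA$ with $\sigma(\cS)\subseteq\cS$. Then $1\in\cS$.
\end{lemma}

\begin{proof}
Order the monomials in the $Y_{a,q}$ by total degree, then lexicographically. Choose $P\in\cS\setminus\{0\}$ with the least leading monomial, and with leading coefficient $1$. The map $\sigma$ changes a monomial only by terms of lower total degree. So $\sigma P-P\in\cS$ involves only smaller monomials, and therefore $\sigma P=P$.

Suppose that $P\neq1$. The derivations $\partial/\partial Y_{a,q}$ commute with $\sigma$. A suitable partial derivative of $P$ is thus a $\sigma$-invariant element
\[
P'=\beta(t)+\sum_{a,q}\gamma_{a,q}Y_{a,q}
\]
with the $\gamma_{a,q}$ not all zero. These are $1$-periodic rational functions, hence constants. The meromorphic function $\widetilde{P'}$ is $1$-periodic.

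Among the pairs with $\gamma_{a,q}\neq0$, take $q$ maximal, and then $a$ maximal. Let $t_k=k+1/(aN)$, where $k\in\Z$ and $|k|$ is large. The function $\beta$ is regular at $t_k$. So is $g^{[q]}(a'Nt)$ for $a'<a$, since $a'Nt_k\notin\Z$. The terms with $q'<q$ have poles of order at most $q$. Hence the coefficient of $(t-t_k)^{-q-1}$ in $\widetilde{P'}$ is
\[
\gamma_{a,q}(-aN)^{-q-1}c_{aNk+1}=\gamma_{a,q}(-aN)^{-q-1}\sgn(k).
\]
This depends on the sign of $k$, which contradicts periodicity.
\end{proof}

\subsection{Proof of the zero estimate}\label{ss:zero}

For a subspace $F'\subseteq\K^\ell$, set
\[
\cM(F')=\big\{G\in\cM\;\big|\;\langle\bm x,\ev_k(G)\rangle\equiv0\bmod t^h\ \text{ for all }\bm x\in F',\ 0\leq k<K\big\}.
\]
This is a $\C[t]$-submodule of $\cM$, because $\ev_k(BG)=B(t+k)\ev_k(G)$ for $B\in\C[t]$. In the basis $\cB$, its elements of weight at most $n$ make up $\bigcap_{\bm x\in F'}\ker\Theta(\bm x)$.

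The module $\cM(F)$ is defined by $dKh$ linear equations. By \eqref{eq:count}, it has a non-zero element of weight at most $n$. Let $G$ be a non-zero element of least weight $n_1\leq n$. It suffices to prove that
\begin{equation}\label{eq:goal}
\dim_\C\big\{G'\in\cM(F_0)\;\big|\;G'=0\text{ or }\wt(G')<n_1\big\}\geq(K-s^5)h.
\end{equation}
Indeed, $\Theta(\bm e)$ is injective on this space, by minimality of $n_1$.

\smallskip
\emph{Step 1: translates of $G$.} Let $\cS$ be the $\C(t)$-span of the $\sigma^jG$, $j\geq0$. It consists of polynomials of degree at most $m$, so its dimension $\rho$ is at most $s^2$. The elements $G,\sigma G,\dots,\sigma^{\rho-1}G$ form a basis of $\cS$: as soon as one translate depends on the previous ones, their span is $\sigma$-stable. Put
\[
V(t)=\prod_{a=1}^A\prod_{u=0}^{aN\rho-1}(aNt-R+u)^{mh},\qquad E(t)=V(t)\prod_{k=K-\rho}^{K-1}(t-k)^h.
\]
By \eqref{eq:par}, $\deg E\leq\rho h(2A^2N+1)\leq\rho hs$. Therefore
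\begin{equation}\label{eq:E}
\rho\deg E\leq s^5h.
\end{equation}

Let $0\leq j<\rho$. Formula \eqref{eq:sigZ} and the description of $P_b$ and $Q_b$ show that $V\sigma^jG\in\cM$. They also give $\wt(\sigma^jZ_{a,q})\leq w$, whence $\wt(\sigma^jG)\leq n_1$.

We claim that $G_j:=E\sigma^jG$ lies in $\cM(F)$. For $k<K-\rho$, the required congruence follows from $\ev_k(G_j)=E(t+k)\ev_{k+j}(G)$. For $K-\rho\leq k<K$, it follows from $G_j\in(t-k)^h\cM$. Thus $G_0,\dots,G_{\rho-1}$ generate a free submodule $\cN'$ of $\cS\cap\cM(F)$, of rank $\rho$, and $\wt(G_j)\leq n_1+\deg E$.

\smallskip
\emph{Step 2: a larger module.} Let $\cN=\cS\cap\cM(F_0)$. It contains $\cN'$ and is free of rank $\rho$. By Lemma \ref{lem:one}, $\C[t]\subseteq\cS$. For $B\in\C[t]$ we have $\langle\bm x,\ev_k(B)\rangle=x_0B(t+k)$. Hence $\C[t]\subseteq\cN$, while a non-zero polynomial of degree less than $Kh$ cannot lie in $\cM(F)$. It follows that
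\begin{equation}\label{eq:index}
\dim_\C\cN/\cN'\geq Kh.
\end{equation}

\smallskip
\emph{Step 3: comparison of degrees.} Choose a basis $e_1,\dots,e_\rho$ of $\cN$ whose weights $w_1,\dots,w_\rho$ have the least possible sum. Attach to $e_i=\sum_\alpha B_\alpha Z^\alpha$ its leading vector $\big([t^{w_i-w|\alpha|}]B_\alpha\big)_\alpha$. These vectors are linearly independent. Otherwise, take a relation with coefficients $\lambda_i$, and an index $i_0$ of largest weight among those with $\lambda_i\neq0$; replacing $e_{i_0}$ by $\sum_i\lambda_it^{w_{i_0}-w_i}e_i$ would lower the sum. Consequently
\[
\wt\Big(\sum_iB_ie_i\Big)=\max_i(\deg B_i+w_i)
\]
for all polynomials $B_i$, not all zero.

Write $G_j=\sum_iB_{j,i}e_i$. Then $\deg B_{j,i}\leq n_1+\deg E-w_i$. With \eqref{eq:index} and \eqref{eq:E}, this gives
\[
Kh\leq\dim_\C\cN/\cN'=\deg\det(B_{j,i})\leq\sum_{i=1}^\rho(n_1-w_i)+s^5h.
\]
The elements $t^ue_i$ with $0\leq u<n_1-w_i$ are linearly independent, lie in $\cM(F_0)$, and have weight less than $n_1$. There are at least $\sum_i(n_1-w_i)\geq(K-s^5)h$ of them. This proves \eqref{eq:goal}, and Proposition \ref{prop:zero}. \qed

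\section{Conclusion}\label{sec:6}

Subsection \ref{ss:crit} contains the criterion. We apply it in Subsection \ref{ss:thm} and deduce the corollaries in Subsection \ref{ss:cor}.

\subsection{An approximation criterion}\label{ss:crit}

\begin{proposition}\label{prop:crit}
Let $\bm\xi\in\C^\ell$ with $\xi_0=1$. Let $F\subseteq\K^\ell$ be a subspace of dimension $d$ such that $\dist(\bm\xi,F)\leq e^{-T}$, where $T\geq1$. Then $F_0=\{\bm x\in F\mid x_0=0\}$ differs from $F$; let $\bm e\in F\setminus F_0$.

Let $\Theta(\bm x)=\sum_jx_j\Theta_j$, where the $\Theta_j$ are matrices over $\cO_\K$ of the same size. Let $U\geq0$ and let $r\geq1$ be an integer. Assume that:
\begin{enumerate}
\item[$(i)$] in every embedding of $\K$, the sum of the squared moduli of all entries of the $\Theta_j$ is at most $e^{2U}$;
\item[$(ii)$] for every $j\geq0$, $\Theta(\bm\xi)$ is within $e^{U-j}$, in operator norm, of a matrix of rank at most $j$;
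\item[$(iii)$] $\Theta(\bm e)$ has rank at least $r$ on $\mathcal{P}=\bigcap_{\bm x\in F_0}\ker\Theta(\bm x)$.
\end{enumerate}
Then
\[
T-\frac{(T+1)^2}{2r}\leq\log H(F)+\delta dU+\log(4).
\]
\end{proposition}

\begin{proof}
Choose $\bm\xi'\in F_\C$ with $\|\bm\xi-\bm\xi'\|\leq e^{-T}$. Then $|\xi'_0|\geq1/2$, and in particular $F_0\neq F$.

Deleting rows preserves $(i)$ and $(ii)$. So we may assume that the matrices have $r$ rows and that $\Theta(\bm e)$ maps $\mathcal{P}$ onto $\C^r$. Let $\Psi$ be the linear map on $\K^\ell\otimes\K^r$ sending $\bm x\otimes\bm y$ to the row vector ${}^t\bm y\,\Theta(\bm x)$. By $(i)$, it has norm at most $e^U$ at each infinite place. Put
\[
\mathcal{E}=F\otimes\K^r,\qquad\mathcal{E}'=\mathcal{E}\cap\ker\Psi,\qquad p=\dim(\mathcal{E}/\mathcal{E}')\leq dr.
\]
If $\bm e\otimes\bm y$ plus an element of $F_0\otimes\K^r$ lies in $\ker\Psi$, then ${}^t\bm y\,\Theta(\bm e)$ vanishes on $\mathcal{P}$, and so $\bm y=0$. Thus
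\begin{equation}\label{eq:ker}
\mathcal{E}'\subseteq F_0\otimes\K^r.
\end{equation}

Let $\omega$ be the exterior product of a basis of $\mathcal{E}'$, and let $\bm u_1,\dots,\bm u_p$ complete this basis to one of $\mathcal{E}$. For a place $v$, set
\[
J_v=\frac{\|\Psi\bm u_1\wedge\dots\wedge\Psi\bm u_p\|_v\;\|\omega\|_v}{\|\bm u_1\wedge\dots\wedge\bm u_p\wedge\omega\|_v}.
\]
This number does not depend on the bases, even if they are chosen over $\K_v$. The space $\mathcal{E}$ is the sum of $r$ copies of $F$ on disjoint sets of coordinates, so $H(\mathcal{E})=H(F)^r$. Since heights are at least $1$,
\begin{equation}\label{eq:prod}\prod_vJ_v^{n_v}=\frac{H(\Psi\mathcal{E})\,H(\mathcal{E}')}{H(\mathcal{E})}\geq H(F)^{-r}.
\end{equation}

At a finite place, take bases of the lattices of $v$-integral vectors. As $\Psi$ has integral entries, we get $J_v\leq1$. At an infinite place, $J_v$ is the norm of the $p$-th exterior power of the map induced by $\Psi$ on $\mathcal{E}/\mathcal{E}'$, endowed with the quotient norm. Hence $J_v\leq e^{pU}$.

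We improve this at the place $v_0$ given by $\K\subset\C$, for which $n_{v_0}=1$. By $(i)$, we have $\|\Theta(\bm\xi)-\Theta(\bm\xi')\|\leq e^{U-T}$. By $(ii)$ and the singular value decomposition, there is then an orthonormal basis $\bm y_0,\dots,\bm y_{r-1}$ of $\C^r$ with
\[
\|\Psi(\bm\xi'\otimes\bm y_j)\|\leq e^{U-j}+e^{U-T}\leq2e^{U-\min(j,T)}.
\]
By \eqref{eq:ker}, the class of $\bm\xi'\otimes\bm y$ in $(\mathcal{E}/\mathcal{E}')_\C$ has norm at least $|\xi_0'|\,\|\bm y\|\geq\|\bm y\|/2$, for every $\bm y\in\C^r$. So the exterior product of the classes of the $\bm\xi'\otimes\bm y_j$ has norm at least $2^{-r}$. Complete these classes by an orthonormal basis of their orthogonal complement. Hadamard's inequality gives
\[
J_{v_0}\leq4^re^{pU}\exp\Big(-\sum_{j=0}^{r-1}\min(j,T)\Big).
\]
Finally,
\[
\sum_{j=0}^{r-1}\min(j,T)\geq rT-\sum_{j\geq0}\max(T-j,0)\geq rT-\frac{(T+1)^2}2 .
\]
Insert these bounds in \eqref{eq:prod}, use $\sum_{v\mid\infty}n_v=\delta$ and $p\leq dr$, and divide the logarithms by $r$.
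\end{proof}

\subsection{Proof of the theorems}\label{ss:thm}

Let $F\subseteq\K^\ell$ have dimension $d$, and put
\[
T=s^7+\frac{\log H(F)}{1-\eta}.
\]
Suppose, contrary to the claim, that $\dist(\bm\xi,F)<e^{-T}$. We take
\[
K=\left\lceil\frac{2T}{\eta s}\right\rceil\geq s^6,\qquad r=(K-s^5)h,\qquad U=3n\log(s).
\]
Propositions \ref{prop:coef}, \ref{prop:sing} and \ref{prop:zero} give assumptions $(i)$, $(ii)$ and $(iii)$ of Proposition \ref{prop:crit}.

Since $s>1000$ and $T\geq s^7$, we have
\[
2T/\eta\leq Ks\leq2.001\,T/\eta,\qquad 2r\geq0.999\,Ks,\qquad (T+1)^2\leq1.001\,T^2.
\]
Using $n\leq8\kappa K$ and \eqref{eq:eta}, we deduce
\[
\frac{(T+1)^2}{2r}\leq0.51\,\eta T,\qquad\delta dU\leq24\,\delta d\kappa K\log(s)=\frac{24}{121}\eta^2Ks\leq0.4\,\eta T.
\]
Also $\log(4)\leq0.01\,\eta T$, because $\eta\geq s^{-1/2}$. Proposition \ref{prop:crit} now yields $(1-\eta)T\leq\log H(F)$, which contradicts the definition of $T$. Theorems \ref{thm:A} and \ref{thm:B} are proved. \qed

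\subsection{Proof of the corollaries}\label{ss:cor}

\begin{proof}[Proof of Corollary \ref{cor:forms}]
Put $r=\ell-d$; it is positive since $d\leq s/800$. Let $\bm a_1,\dots,\bm a_r\in\cO_\K^\ell$ be linearly independent, with all conjugates of norm at most $B$, and let $\mu=\max_j|\bm a_j\cdot\bm\xi|$. Let $F$ be the common kernel of the forms $\bm x\mapsto\bm a_j\cdot\bm x$. It has dimension $d$. Up to order and signs, its Pl\"ucker coordinates are those of $\bm a_1\wedge\dots\wedge\bm a_r$. If $\Omega$ is the Euclidean norm of this exterior product, we thus have
\[
H(F)\leq\Omega B^{(\delta-1)r}\leq B^{\delta r}.
\]

We know that $\dist(\bm\xi,F)>0$. Take an orthonormal basis $\bm u_1,\dots,\bm u_r$ of $F_\C^\perp$ such that the projection of $\bm\xi$ on $F_\C^\perp$ is $\dist(\bm\xi,F)\bm u_1$. Then $\Omega=|\det(\bm a_j\cdot\bm u_l)|$. Expanding along the first column gives $\Omega\dist(\bm\xi,F)\leq r\mu B^{r-1}$. By Theorem \ref{thm:A} or \ref{thm:B},
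\[
r\mu B^{\delta r-1}\geq H(F)\dist(\bm\xi,F)\geq e^{-s^7}H(F)^{-\eta/(1-\eta)}\geq e^{-s^7}B^{-\delta r\eta/(1-\eta)}.
\]
So $\mu\geq r^{-1}e^{-s^7}B^{1-\delta r/(1-\eta)}$, and some $\bm a_j$ violates \eqref{eq:small}. Hence the solutions span a subspace of dimension at most $\ell-d-1$. Any subspace has a complement spanned by coordinate vectors, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
Let $d$ be the dimension of the $\K$-span of the coordinates of $\bm\xi_m$. The $\K$-linear relations among them cut out a subspace $F$ of dimension $d$ with $\dist(\bm\xi_m,F)=0$. So $\eta_m\geq1$ for this $d$. For $m=2$, this is the first claim. For $m=1$, it reads
\[
d\big(N+\sqrt{Nd}\big)\geq\frac{s}{121\,\delta\log(s)}.
\]
As $s\to\infty$ it follows that $d\geq(1+o(1))\big(s/(121\,\delta\sqrt N\log(s))\big)^{2/3}$. Removing the coordinate $1$ lowers the dimension by at most one, and $121^{-2/3}>0.0408$.
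\end{proof}

\end{document}
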